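\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\si}{\sigma}
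\newcommand{\Ufix}{U'_{\mathrm{fix}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Abelian-by-nilpotent polycyclic groups]{Quasi-isometric classification of abelian-by-nilpotent polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two unimodular completely solvable Lie groups with abelian exponential radicals are quasi-isometric only if they are isomorphic. This proves Cornulier's conjecture for such groups, and classifies the abelian-by-nilpotent polycyclic groups, in particular the metabelian ones, up to quasi-isometry. The proof uses the recent bounded height theorem and the recent classification of nilpotent groups. The main step is to find, by steering a matrix-valued martingale, a coset of a Cartan subgroup along which the linear action on the exponential radical is preserved up to bounded error.
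\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Lie group is \emph{completely solvable} if it is connected and simply connected and its adjoint representation is triangular over $\R$. Every connected Lie group, and every virtually polycyclic group, is quasi-isometric to a completely solvable group, its \emph{real shadow} \cite{Cor08,CKLNO}. The quasi-isometric classification of these groups is therefore governed by the following conjecture \cite{Cor18}.

\begin{conjecture}[Cornulier]\label{conj}
Quasi-isometric completely solvable Lie groups are isomorphic.
\end{conjecture}

The \emph{exponential radical} of a completely solvable group $G$ is the stable term of its lower central series. We are concerned with the case when this subgroup is abelian. Then $G=V\rtimes N$, where $V$ is a vector space and $N$ is a nilpotent group acting on $V$ with nonzero weights. For context we first recall what is known at the two ends of this class.
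\begin{itemize}
\item \emph{$N$ is abelian.} Farb and Mosher \cite{FM} classified the finitely presented nonpolycyclic abelian-by-cyclic groups by studying height-respecting quasi-isometries of $\R^n\rtimes\R$, and raised the polycyclic case as a problem. Eskin, Fisher and Whyte \cite{EFW} described the quasi-isometries of $\mathrm{Sol}$, and Peng \cite{Peng} those of the nondegenerate unimodular groups $\R^n\rtimes\R^k$; see also \cite{Dym}. Xie \cite{Xie} classified the negatively curved groups $\R^n\rtimes \R$.
\item \emph{$V$ is trivial.} The asymptotic cone \cite{Pansu} and the real cohomology algebra \cite{Shalom,Sauer,GK} of a nilpotent group are quasi-isometry invariants. The full conjecture for nilpotent groups was proved very recently in two AI-generated papers; see \cite[\S1.3]{MY}.
\end{itemize}
For a general group $V\rtimes N$ one has to find a single isomorphism $N\to N'$ which also matches the actions on $V$ and $V'$. To our knowledge this has not been done before. Our main result does it for all unimodular groups in the class.

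\begin{theorem}\label{thm_main}
Let $G$ and $G'$ be unimodular completely solvable Lie groups with abelian exponential radicals. If $G$ and $G'$ are quasi-isometric, then they are isomorphic.
\end{theorem}

\begin{corollary}\label{cor_polycyclic}
Two polycyclic groups which are virtually abelian-by-nilpotent are quasi-isometric if and only if their real shadows are isomorphic. In particular this holds for metabelian polycyclic groups.
\end{corollary}

No assumption is made on the multiplicities of the weights, on the unipotent part of the action, or on its kernel. The following example shows that it would not suffice to recover $N$ and its image in $\GL(V)$ separately.

\begin{example}
Let $N$ be a simply connected nilpotent Lie group all of whose automorphisms are unipotent \cite{Dyer}, and let $t:N\to\R$ be a nonzero homomorphism. For $c>0$ let $G_c=\R^2\rtimes N$, where $N$ acts by $\mathrm{diag}(e^{ct},e^{-ct})$. Neither $N$ nor its image in $\GL(\R^2)$ depends on $c$. An isomorphism $G_c\to G_{c'}$ would induce an automorphism of $N$ multiplying $t$ by $\pm c/c'$, which forces $c=c'$. By Theorem~\ref{thm_main} the groups $G_c$ are pairwise not quasi-isometric.
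\end{example}

\begin{remark}
We use two results from 2026 preprints, both stated in Subsection~\ref{subsec_quoted}: the bounded height theorem of \cite{OAI}, and the classification of nilpotent groups. Only their statements are needed. Sections~\ref{sec_structure}--\ref{sec_coset} are independent of both. Unimodularity enters only through the first, so for height-respecting quasi-isometries it can be dropped (Theorem~\ref{thm_height}). We do not settle Conjecture~\ref{conj} for nonabelian exponential radicals, or for general quasi-isometries of nonunimodular groups.
\end{remark}

Here is an outline of the proof. After a bounded perturbation, a height-respecting quasi-isometry has the form
$$
f(v,n)=(F(v),\si(v,n)),
$$
where $F:V\to V'$ is a homeomorphism and each $\si(v,\cdot):N\to N'$ is a quasi-isometry. We would like one of the maps $\si(v,\cdot)$ to intertwine the two linear actions up to bounded error. It would then extend to a quasi-isometry between larger nilpotent groups whose isomorphism types record these actions, and the nilpotent classification could be applied to those groups.

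The obstacle is that this intertwining can fail for almost every $v$, because $F$ may be a shear by a function in the Zygmund class (Example~\ref{ex_zygmund}). One cannot simply average over $v$, since an average of quasi-isometries need not be a quasi-isometry. We first show that $F$ is affine in enough directions to make the failure an additive quantity. This quantity is then a martingale as one zooms in on $V$. After passing to a limit of translates of $f$, we choose $v$ one scale at a time so that the martingale stays bounded.

\subsection*{Suggestions for reading}
Section~\ref{sec_results} deduces the main theorem from two statements. The first is proved in Sections~\ref{sec_structure}--\ref{sec_coset}, and it may help to look at Subsection~\ref{subsec_overview} before starting on them. The second is proved in Section~\ref{sec_nilpotent}, which can be read on its own.

\section{Preliminaries}

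All Lie groups carry left invariant Riemannian metrics, and $|n|$ denotes the distance from $n$ to the identity. The letter $C$ denotes constants which may change from line to line.

\subsection{Groups with abelian exponential radical}

Let $G$ be completely solvable and let $N$ be a Cartan subgroup. The Lie algebra of $G$ is the direct sum of that of $N$ and the generalized weight spaces of $N$ with nonzero weight. The latter spaces generate the Lie algebra of the exponential radical $V$ \cite[\S4]{CT}. If $V$ is abelian it follows that
$$
G=V\rtimes N,\qquad (v,n)(w,m)=(v+nw,nm),\qquad V=\bigoplus_{\chi\in\Sigma}V_\chi ,
$$
where $\Sigma$ is a finite set of nonzero homomorphisms $N\to\R$. We set $V_\chi=\{0\}$ for $\chi\notin\Sigma$, and choose a Euclidean norm on $V$ for which the $V_\chi$ are orthogonal. We have
\begin{equation}\label{eq_poly}
n|_{V_\chi}=e^{\chi(n)}u_\chi(n),\qquad \|u_\chi(n)^{\pm1}\|\le C(1+|n|)^C,
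\end{equation}
where $u_\chi$ is a unipotent representation of $N$.

The distance from $(v,n)$ to $(w,m)$ is bounded exactly when $n^{-1}(w-v)$ and $n^{-1}m$ are bounded. The projection $G\to N$ is Lipschitz. Each $V_\chi$ is contracted exponentially by an element of $N$, so
\begin{equation}\label{eq_log}
d\big((v,n),(v+w,n)\big)\le C\log(2+|n^{-1}w|).
\end{equation}

The \emph{height} is the projection $\pi:G\to W:=N/\bigcap_{\chi}\ker\chi$. We regard the weights also as linear forms on the vector space $W$. Primes refer to a second group $G'=V'\rtimes N'$ of the same kind.

\begin{definition}
A quasi-isometry $f:G\to G'$ is \emph{height-respecting} if $\pi'\circ f-A\circ\pi$ is bounded for some linear isomorphism $A:W\to W'$. In that case we always identify $W$ with $W'$ by $A$.
\end{definition}

\subsection{Two quoted theorems}\label{subsec_quoted}

\begin{theorem}[Bounded height {\cite[\S1.2]{OAI}}]\label{thm_oai}
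Let $G$ be a unimodular completely solvable Lie group, and let $\pi:G\to W$ be the quotient by the common kernel of the weights of the adjoint representation. For every quasi-isometry $h:G\to G$ there is an $A\in\GL(W)$ such that $\pi\circ h-A\circ\pi$ is bounded.
\end{theorem}

\begin{theorem}[Nilpotent classification]\label{thm_nil}
Quasi-isometric simply connected nilpotent Lie groups are isomorphic.
\end{theorem}

We quote Theorem~\ref{thm_nil} from Manin and Young \cite[\S1.3]{MY}. It is due to the two papers listed there as references 15 and 16.

\subsection{Translates and limits}

If $f:G\to G'$ is a quasi-isometry and $g\in G$, the \emph{translate} of $f$ by $g$ is
$$
f^g(h):=f(g)^{-1}f(gh).
$$
The translates of $f$ have compact closure in the topology of pointwise convergence. This closure is invariant under translation, and consists of quasi-isometries with uniform constants; compare \cite{Shalom}. By a \emph{limit} of a sequence of translates we mean a cluster point in this topology.

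\section{Statement of results and initial reductions}\label{sec_results}

From now on $G=V\rtimes N$ and $G'=V'\rtimes N'$ have abelian exponential radicals. They need not be unimodular.

\begin{theorem}\label{thm_height}
If there is a height-respecting quasi-isometry $G\to G'$, then $G$ and $G'$ are isomorphic.
\end{theorem}

This follows from the next two theorems, which are proved later in the paper.

\begin{theorem}\label{thm_coset}
Suppose there is a height-respecting quasi-isometry $G\to G'$. Then $\Sigma=\Sigma'$. Moreover, there are a quasi-isometry $\phi:N\to N'$ with $\pi'\circ\phi=\pi$, and linear isomorphisms $L_\chi:V_\chi\to V'_\chi$, such that the maps
$$
u'_\chi(\phi(n))^{-1}\,L_\chi\, u_\chi(n),\qquad n\in N,\ \chi\in\Sigma,
$$
and their inverses are uniformly bounded.
\end{theorem}

\begin{theorem}\label{thm_relative}
Let $p:N\to Q$ and $p':N'\to Q$ be epimorphisms of simply connected nilpotent Lie groups. Let $\phi:N\to N'$ be a quasi-isometry such that $p'\circ\phi$ is at bounded distance from $p$. Let finitely many nonzero homomorphisms $\chi:Q\to\R$ and finitely many unipotent representations $u$ of $Q$ be given. Then there is an isomorphism $\psi:N\to N'$ such that $\chi\circ p'\circ\psi=\chi\circ p$ for each given $\chi$, and $u\circ p'\circ\psi$ is equivalent to $u\circ p$ for each given $u$.
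\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm_height} using Theorems~\ref{thm_coset} and \ref{thm_relative}]
Identify $V_\chi$ with $V'_\chi$ by $L_\chi$. Consider the homomorphisms $p=(\pi,(u_\chi)_\chi)$ and $p'=(\pi',(u'_\chi)_\chi)$ from $N$ and $N'$ to the real algebraic group $W\times\prod_\chi\GL(V_\chi)$. Their images $Q$ and $Q'$ are connected unipotent subgroups, and hence are algebraic and simply connected. By Theorem~\ref{thm_coset}, the elements $p'(\phi(n))^{-1}p(n)$ lie in a compact set $K$. Thus $Q=Q^{-1}\subset K^{-1}Q'$.

A unipotent group has no nontrivial rational characters. So by Chevalley's theorem $Q'$ is the stabilizer of a vector $w$ in a rational representation of the ambient group. The orbit $Qw\subset K^{-1}w$ is bounded and is the image of a polynomial map, so it is a point. Therefore $Q\subset Q'$. Since $\phi$ is coarsely onto, the same argument gives $Q'\subset Q$.

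As $K\cap Q$ is compact, Theorem~\ref{thm_relative} applies. The weights $\chi$ and the representations $u_\chi$ factor through $Q$. We obtain an isomorphism $\psi:N\to N'$ which preserves each weight, and such that $u'_\chi\circ\psi$ is equivalent to $u_\chi$. By \eqref{eq_poly}, $\psi$ extends to an isomorphism $V\rtimes N\to V'\rtimes N'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $f:G\to G'$ be a quasi-isometry with coarse inverse $\bar f$. Apply Theorem~\ref{thm_oai} to the quasi-isometry $(g,g')\mapsto(\bar f(g'),f(g))$ of $G\times G'$, and restrict to each factor. This gives linear maps $A:W\to W'$ and $\bar A:W'\to W$ such that $\pi'\circ f-A\circ\pi$ and $\pi\circ\bar f-\bar A\circ\pi'$ are bounded. They are inverse to each other, so $f$ is height-respecting. Now apply Theorem~\ref{thm_height}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_polycyclic}]
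After passing to a subgroup of finite index, such a group $\Gamma$ is an abelian-by-nilpotent uniform lattice in a simply connected solvable Lie group $S$ \cite{Rag}. Its real shadow is obtained from $S$ by removing the imaginary parts of the roots. The shadow is unimodular, is quasi-isometric to $\Gamma$, and has the same exponential radical as $S$ \cite{Cor08,CKLNO}. By Theorem~\ref{thm_main} it suffices to check that this radical is abelian.

Choose an abelian term of the lower central series of $\Gamma$ contained in $[\Gamma,\Gamma]$. Its logarithms span an abelian subalgebra $\fa$ of the nilradical. Since $\Gamma$ meets the nilradical in a lattice \cite{Rag}, $\Ad\Gamma$ acts unipotently modulo $\fa$. By cocompactness there is a $\gamma\in\Gamma$ at which no nonzero real part of a root vanishes. The generalized eigenspaces of $\Ad\gamma$ with eigenvalues off the unit circle generate the Lie algebra of the exponential radical, and they lie in $\fa$.
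\end{proof}

\section{Structure of height-respecting quasi-isometries}\label{sec_structure}

In this section we put a height-respecting quasi-isometry in a normal form, and reduce Theorem~\ref{thm_coset} to a statement about one weight. For abelian $N$, normal forms of this kind appear in \cite{FM,Dym,Peng}.

\subsection{Straightening}

\begin{definition}
A quasi-isometry $f:G\to G'$ is \emph{straight} if it sends the identity to the identity and
$$
f(v,n)=(F(v),\si(v,n)),\qquad \pi'(\si(v,n))=\pi(n).
$$
\end{definition}

Translates and limits of straight maps are straight.

\begin{lemma}\label{lem_straight}
Up to a bounded perturbation and a left translation, every height-respecting quasi-isometry is straight. If $f=(F,\si)$ is straight, then $F$ is a bijection, $f$ has a straight coarse inverse $(F^{-1},\bar\si)$, and each $\si(v,\cdot):N\to N'$ is a quasi-isometry. The constants in the second assertion depend only on those of $f$.
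\end{lemma}

\begin{proof}
Write $f(v,n)=(y(v,n),\si(v,n))$. After multiplying on the right by bounded elements of $N'$, we may assume that heights are preserved exactly.

Fix $v\in V$, $\chi\in\Sigma'$, and $a\in N$ with $\chi(a)=-1$. If $n_0,n,m\in N$ and $d(n,m)\le 1+|a|$, then \eqref{eq_poly} gives
\begin{equation}\label{eq_step}
\big|\si(v,n_0)^{-1}\big(y_\chi(v,m)-y_\chi(v,n)\big)\big|\le Ce^{\chi(n)-\chi(n_0)}(1+d(n_0,n))^C .
\end{equation}
Summing along the points $n_0a^k$, $k\geq 0$, we see that $y_\chi(v,n_0a^k)$ has a limit $F_\chi(v)$, and that $|\si(v,n_0)^{-1}(F_\chi(v)-y_\chi(v,n_0))|\le C$.

The limit does not depend on $n_0$. Indeed, let $\gamma$ be a path in $N$ from $n_0$ to $n_1$. Since $N$ is nilpotent, the length of $\gamma a^k$ is at most polynomial in $k$, while $\chi=-k+O(1)$ along it. So \eqref{eq_step} gives $y_\chi(v,n_1a^k)-y_\chi(v,n_0a^k)\to0$. Thus $f$ is at bounded distance from $(F(v),\si(v,n))$, where $F=(F_\chi)_\chi$. A left translation makes this map straight.

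Now let $f$ be straight. The same argument gives a coarse inverse $(\bar F(v'),\bar\si(v',n'))$ which preserves heights exactly. Then $n^{-1}(\bar F(F(v))-v)$ is bounded as $n$ ranges over $N$. All weights are nonzero, so $\bar F\circ F=\mathrm{id}$. Likewise $F\circ\bar F=\mathrm{id}$. Changing $\bar\si$ at the identity makes the coarse inverse straight. Finally $\si(v,\cdot)$ and $\bar\si(F(v),\cdot)$ are coarsely Lipschitz and coarsely inverse to each other.
\end{proof}

Let $f=(F,\si)$ be straight. Write $B_R$ and $B'_R$ for the closed balls of radius $R$ about the origin. Since $f$ and its coarse inverse preserve bounded distances, for every $R$ there is an $R'$ such that, for all $(v,n)$,
\begin{equation}\label{eq_ellipsoids}
\begin{aligned}
F(v+nB_R)&\subset F(v)+\si(v,n)B'_{R'},\\
F(v)+\si(v,n)B'_R&\subset F(v+nB_{R'}).
\end{aligned}
\end{equation}

\subsection{The diagonal blocks}

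\begin{lemma}\label{lem_triangular}
If $w\in V_\omega$ and $\omega\notin[1,\infty)\chi$, then $F_\chi(v+w)=F_\chi(v)$.
\end{lemma}

\begin{proof}
The hypothesis allows us to choose $b\in N$ with $\chi(b)<0$ and $\chi(b)<\omega(b)$. For $k\geq1$, cut the segment from $v$ to $v+w$ into at most $Ck^C(1+e^{-k\omega(b)})$ steps lying in $b^kB_1$. At a point $v_1$ of the segment we have $|\si(v_1,b^k)|\le Ck$. So by \eqref{eq_poly} and \eqref{eq_ellipsoids}, each step changes $F_\chi$ by at most $Ck^Ce^{k\chi(b)}$. The sum tends to $0$ as $k\to\infty$.
\end{proof}

Order $\Sigma\cup\Sigma'$ by decreasing norm, breaking ties arbitrarily. By Lemma~\ref{lem_triangular}, $F_\chi(v)$ depends only on $v_\chi$ and on the components of $v$ with earlier weights. The same holds for $F^{-1}$. Consequently, for every $v\in V$ the \emph{diagonal block}
$$
V_\chi\to V'_\chi,\qquad w\mapsto F_\chi(v+w)-F_\chi(v),
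$$
is a bijection, whose inverse is the diagonal block of $F^{-1}$ at $F(v)$. Taking $\chi$-components, we see that \eqref{eq_ellipsoids} also holds for $F_\chi$, with the balls taken in $V_\chi$ and $V'_\chi$.

Apply this with $n=a^k$, where $\chi(a)=-1$ and $k\to\infty$. We find that the diagonal blocks are homeomorphisms, with local moduli of continuity depending only on the constants of $f$. In particular $\dim V_\chi=\dim V'_\chi$ and $\Sigma=\Sigma'$.

\subsection{Reduction to one weight}

\begin{definition}
A straight map $(F,\si)$ is \emph{$\chi$-exact} if there is a linear isomorphism $L:V_\chi\to V'_\chi$ such that the maps $\si(0,n)^{-1}Ln:V_\chi\to V'_\chi$, $n\in N$, and their inverses are uniformly bounded.
\end{definition}

\begin{proposition}\label{prop_one_weight}
Let $f$ be straight and let $\chi\in\Sigma$. Then the closure of $\{f^g: g\in V_\chi\rtimes N\}$ contains a $\chi$-exact map.
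\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_coset} using Proposition~\ref{prop_one_weight}]
Start with a straight map and apply the proposition to each weight in order. We must check that the step for $\chi$ preserves exactness for an earlier weight $\omega$.

Suppose $f$ is $\omega$-exact, with linear map $L$. For $v\in V_\chi$ we have $F_\omega(v+\cdot)=F_\omega$. So by \eqref{eq_ellipsoids} for $F_\omega$, the map $\si(v,n)^{-1}\si(0,n)$ and its inverse are bounded on $V'_\omega$, uniformly in $v$ and $n$. Hence for $g=(v,m)\in V_\chi\rtimes N$ the translate $f^g$ is $\omega$-exact, with linear map $\si(v,m)^{-1}Lm$ and with a bound independent of $g$. This property passes to the closure.

We end with a straight map which is exact for every weight, and we take $\phi=\si(0,\cdot)$.
\end{proof}

\section{Rigidity of a diagonal block}\label{sec_block}

\subsection{Notation}

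In this section and the next we fix $\chi\in\Sigma$. Put $U=V_\chi$, $U'=V'_\chi$ and $d=\dim U$, and let $B$ be the closed unit ball of $U$. For a straight map $f=(F,\si)$, let
$$
\Phi:=F_\chi|_U:U\to U'.
$$
This is a homeomorphism with $\Phi(0)=0$, and it satisfies \eqref{eq_ellipsoids}. By Lemma~\ref{lem_straight}, whatever we prove about $\Phi$ applies also to $\Phi^{-1}$.

Choose $a\in N$ and $a'\in N'$ with $\chi(a)=\chi(a')=-1$. Let $N_0\subset N$ and $N_0'\subset N'$ be the kernels of $\chi$. They act unipotently on $U$ and $U'$. Let $\fn_0,\fn_0'$ be their Lie algebras, and set
$$
U_0:=\fn_0U,\qquad U_0':=\fn_0'U',\qquad \Ufix:=\{y\in U':\fn_0'y=0\}.
$$
These subspaces are invariant under $N$ or $N'$, and $(q-1)U\subset U_0$ for $q\in N_0$. On $U'/U_0'$ and on $\Ufix$, an element $n'\in N'$ with $\chi(n')=-k\in\Z$ acts as $(a')^k$. For $q\in N_0$ we write $\|q\|$ for the operator norm on $U$.

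\subsection{Affine and equivariant behavior}

The ellipsoids $qa^kB$, $q\in N_0$, can be very long while having very small volume. This is the source of the rigidity in this section.

\begin{lemma}\label{lem_thin}
Let $g$ be a vector-valued function on $U$. Suppose that its oscillation satisfies
$$
\osc(g;\,v+qa^kB)\le Ce^{-k/2}\log^C(2+\|q\|)
$$
for all $v\in U$, $q\in N_0$ and $k\ge0$. Then $g$ is invariant under translation by $U_0$.
\end{lemma}

\begin{proof}
Choose constants $c_0,\dots,c_d$ such that $P'(0)=\sum_jc_jP(j)$ for all polynomials $P$ of degree at most $d$. Let $s\in\fn_0$, $h\in U$ and $t=e^{2k}$. Since $s$ acts nilpotently,
$$
sh=\sum_{j=0}^d q_j\Big(\frac{c_jh}{t}\Big),\qquad q_j:=\exp(jts).
$$
For large $k$ we have $c_jh/t\in a^kB$ and $\log(2+\|q_j\|)\le Ck$. Hence $|g(v+sh)-g(v)|\le Ck^Ce^{-k/2}$, which tends to $0$. The vectors $sh$ generate $U_0$ additively.
\end{proof}

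\begin{proposition}\label{prop_block}
\mbox{}
\begin{enumerate}
\item $\Phi$ restricts to a linear isomorphism $U_0\to U_0'$, and $\Phi(v+w)=\Phi(v)+\Phi(w)$ for $v\in U$, $w\in U_0$.
\item For every $q\in N_0$ there is a $\tau(q)\in\GL(U')$ such that, for all $v,h\in U$,
$$
\Phi(v+qh)-\Phi(v)=\tau(q)\big(\Phi(v+h)-\Phi(v)\big).
$$
\item For every $q'\in N_0'$ the map $(q'-1)\circ\Phi$ is linear.
\end{enumerate}
\end{proposition}

\begin{proof}
By Engel's theorem there are linear coordinates $z_1,\dots,z_d$ on $U'$ such that, for every $n'\in N'$,
$$
\lambda_i^{n'}:=e^{\chi(n')}z_i\circ (n')^{-1}\in z_i+\operatorname{span}(z_1,\dots,z_{i-1}).
$$
Put $\Phi_i=z_i\circ\Phi$ and $\Delta_w\Phi=\Phi(\cdot+w)-\Phi$.

(1). We show by induction on $i$ that $\Delta_w\Phi_i$ is constant for every $w\in U_0$. Fix $v\in U$ and $n\in N$, and let $\si_0=\si(v,n)$ and $\si_1=\si(v+w,n)$. By the induction hypothesis, $\Delta_w\Phi_i$ differs from $\lambda_i^{\si_0}\circ\Delta_w\Phi$ by a constant. By \eqref{eq_ellipsoids}, the latter function has oscillation at most $Ce^{\chi(n)}(1+\|\si_0^{-1}\si_1\|)$ on $v+nB$. The element $\si_0^{-1}\si_1$ has height zero, and its length is bounded by means of \eqref{eq_log}. So \eqref{eq_poly} gives
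\begin{equation}\label{eq_osc}
\osc(\Delta_w\Phi_i;\,v+nB)\le Ce^{\chi(n)}\log^C(2+|n^{-1}w|).
\end{equation}

Take $n=qa^k$ in \eqref{eq_osc}, and note that $\|q^{-1}\|\le\|q\|^{d-1}$. Lemma~\ref{lem_thin} shows that $\Delta_w\Phi_i$ is invariant under $U_0$. Hence for fixed $v$ the continuous function $w\mapsto\Delta_w\Phi_i(v)$ is additive on $U_0$, and so it is linear. For $v_1\in v+B$, the linear function $w\mapsto\Delta_w\Phi_i(v_1)-\Delta_w\Phi_i(v)$ grows sublinearly, by \eqref{eq_osc} with $n$ the identity. It therefore vanishes, and the induction is complete.

It remains to see that $\Phi(U_0)=U_0'$. The composition of $\Phi$ with the projection to $U'/U_0'$ has oscillation at most $C\|(a')^k\|\le Ce^{-k/2}$ on $v+qa^kB$. By Lemma~\ref{lem_thin} we get $\Phi(U_0)\subset U_0'$. The same argument for $\Phi^{-1}$ gives equality.

(2). Let $S_i=\operatorname{span}(\Phi_1,\dots,\Phi_{i-1})$. We show by induction on $i$ that $\Phi_i\circ q-\Phi_i\in S_i$ for all $q\in N_0$. By the induction hypothesis, $S_i$ is invariant under precomposition with $N_0$.

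Fix $k\in\Z$. By \eqref{eq_ellipsoids}, the function $\lambda_i^{\si(0,qa^k)}\circ\Phi\circ q$ is bounded by $Ce^{-k}$ on $a^kB$. It differs from $\Phi_i\circ q$ by an element of $S_i$. So the class of $\Phi_i\circ q-\Phi_i$ in the normed space $C^0(a^kB)/S_i$ is bounded independently of $q$. On the other hand, (1) gives
$$
\Phi_i\circ q-\Phi_i=\Phi_i|_{U_0}\circ(q-1),
$$
which is a polynomial function of $q$. A bounded polynomial is constant, so the class vanishes. Thus on $a^kB$ the function $\Phi_i\circ q-\Phi_i$ is a linear combination of $\Phi_1,\dots,\Phi_{i-1}$. The coefficients are unique because $\Phi$ is a homeomorphism. Letting $k\to-\infty$ completes the induction.

We have shown that $\Phi\circ q=\tau(q)\circ\Phi$ for some unipotent $\tau(q)$. Since $v-qv\in U_0$, assertion (1) gives
$$
\Phi(v+qh)=\tau(q)\Phi(v+h)+\Phi(v-qv).
$$
Subtracting the case $h=0$ yields (2).

(3). Apply (2) to $\Phi^{-1}$. We get a linear map $\tau'(q')$ with $q'\Phi(v)=\Phi(\tau'(q')v)$. Since $(q'-1)\Phi(v)\in U_0'$, assertion (1) for $\Phi^{-1}$ gives
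$$
\tau'(q')v=v+\Phi^{-1}\big((q'-1)\Phi(v)\big).
$$
As $\Phi^{-1}$ is linear and injective on $U_0'$, (3) follows.
\end{proof}

Combining Proposition~\ref{prop_block}(2) with \eqref{eq_ellipsoids}, we obtain the following bound on $U'$:
\begin{equation}\label{eq_tau}
\|\si(v,qn)^{-1}\tau(q)\si(v,n)\|\le C\qquad(v\in U,\ q\in N_0,\ n\in N).
\end{equation}

\section{Choosing the coset}\label{sec_coset}

In this section we prove Proposition~\ref{prop_one_weight}.

\subsection{Overview of the proof}\label{subsec_overview}

By \eqref{eq_tau}, $\si$ is under control in the directions of $N_0$. Only the direction of $a$ remains, and there the behavior really does depend on $v$.

\begin{example}\label{ex_zygmund}
Let $(t,s)\in N=\R^2$ act on $V=\R^2$ by $e^t\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. Let $Z:\R\to\R$ be a continuous function in the Zygmund class, and let $Z_t$ be its mollification at scale $e^t$. Then
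$$
F(v_1,v_2)=(v_1+Z(v_2),v_2),\qquad \si(v,(t,s))=(t,\,s+Z_t'(v_2))
$$
define a height-respecting quasi-isometry. Its translate to the coset through $v$ is exact only if the slopes $Z_t'(v_2)$ are bounded in $t$. For a Weierstrass function this fails at almost every point.
\end{example}

The slopes of a Zygmund function behave like a martingale with bounded increments. This is the classical way to find exceptional points where they stay bounded \cite{AP,Mak}. We use the same idea, with two additions. Our martingale is vector-valued, so we first pass to a limit in which it can be pushed in every relevant direction (Lemma~\ref{lem_gain}). Also, if $a$ has Jordan blocks, then iterated sums of the martingale must be kept bounded too (Lemma~\ref{lem_steer}). A similar problem occurs in sigma-delta quantization \cite{DD}.

\subsection{Set-up}

Let $b_0,b_1,\dots$ be independent random vectors with a common smooth density, which is supported in $B$ and positive in its interior. Then $Y=\sum_{j\geq0}a^jb_j$ has a smooth compactly supported density.

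A \emph{node} is a pair $x=(v,k)\in U\times\Z$. We identify it with the element $(v,a^k)$ of $G$. Its \emph{children} are the nodes $(v+a^kb,k+1)$, $b\in B$, and they lie at bounded distance from it. Let $D(v,k):U\to U'$ be the derivative at $v$ of the smooth map $v\mapsto\E\,\Phi(v+a^kY)$. Since $Y=b_0+aY'$ with $Y'$ an independent copy of $Y$, we have
\begin{equation}\label{eq_mean}
D(v,k)=\E\, D(v+a^kb_0,k+1).
\end{equation}
Differentiating the density of $Y$ and using \eqref{eq_ellipsoids}, we get
\begin{equation}\label{eq_Dbound}
\|\si(v,a^k)^{-1}D(v,k)a^k\|\le C .
\end{equation}
By Proposition~\ref{prop_block}(1) and (2), every node $x$ satisfies
\begin{equation}\label{eq_Dequiv}
D(x)|_{U_0}=\Phi|_{U_0},\qquad D(x)q=\tau(q)D(x)\quad(q\in N_0).
\end{equation}
By Proposition~\ref{prop_block}(3), all differences $D(x)-D(x')$ belong to $\cH:=\Hom(U,\Ufix)$. The operator
$$
T\xi:=(a')^{-1}\xi a
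$$
on $\cH$ is unipotent, and $\si(v,a^k)^{-1}\xi a^k=T^k\xi$ for $\xi\in\cH$. It follows that the function $D^g$ associated with the translate $f^g$, where $g=(v,a^j)$, satisfies
\begin{equation}\label{eq_Dtranslate}
D^g(h,k)-D^g(0,0)=T^j\big(D(v+a^jh,j+k)-D(v,j)\big).
\end{equation}
When straight maps with uniform constants converge, the maps $\Phi$ converge locally uniformly, and so $D$ converges at every node.

Let $\cH(f)$ be the smallest $T$-invariant subspace of $\cH$ containing all the differences $D(x)-D(x')$. In the closure appearing in Proposition~\ref{prop_one_weight}, choose a map for which this subspace has least dimension. We rename this map $f$, and put
$$
\cH_0:=\cH(f),\qquad L:=D(0,0).
$$
By \eqref{eq_Dtranslate}, translating by nodes and taking limits cannot enlarge the subspace. By minimality, these operations leave it unchanged.

\subsection{Pushing the martingale}

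We call a linear form $e$ on $\cH_0$ \emph{invariant} if $e\circ T=e$.

\begin{lemma}\label{lem_gain}
There are $\delta>0$ and $\ell\ge1$ with the following property. For every node $x$ and every invariant form $e$ of norm one, some descendant $x'$ of $x$, exactly $\ell$ generations later, satisfies $e(D(x')-D(x))\ge\delta$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $j$ there are a node $x_j$ and an invariant form $e_j$ of norm one such that $e_j(D(x')-D(x_j))<1/j$ for all descendants $x'$ of $x_j$ in generation $j$. By \eqref{eq_mean}, the same inequality holds in the earlier generations.

Translate by $x_j$ and pass to a limit. By \eqref{eq_Dtranslate} we obtain a map $f^*$ and an invariant form $e\neq0$ such that $e(D^*(x')-D^*(0,0))\le0$ for all descendants $x'$ of $(0,0)$. By \eqref{eq_mean} and continuity, equality holds for all of them. In particular it holds at the nodes $(v,k)$ with $v\in B$ and $k\ge1$.

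Let $f^{**}$ be a limit of the translates of $f^*$ by $(0,a^j)$ as $j\to\infty$. For fixed $(h,k)$ and large $j$ we have $a^jh\in B$ and $j+k\geq 1$. So \eqref{eq_Dtranslate} shows that $\cH(f^{**})\subset\ker e$. This contradicts the minimality of $\cH_0$.
\end{proof}

\begin{lemma}\label{lem_invertible}
$L$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\varpi:U'\to U'/U_0'$ be the projection. The formula for $T$ also defines a unipotent operator on $\Hom(U,U'/U_0')$. By \eqref{eq_Dbound}, $T^k(\varpi D(v,k))$ is bounded over all nodes. By \eqref{eq_mean}, it follows that $T^k(\varpi L)$ is bounded for $k\ge0$.

Suppose that $\varpi\cH_0\neq\{0\}$. This space is $T$-invariant and $T$ is unipotent, so it carries a nonzero $T$-invariant linear form $e$. By the preceding paragraph,
$$
e\big(\varpi(D(v,k)-L)\big)=e\big(T^k(\varpi D(v,k))-T^k(\varpi L)\big)
$$
is bounded for $k\ge0$. But repeated use of Lemma~\ref{lem_gain} makes it arbitrarily large. Hence $\varpi\cH_0=\{0\}$.

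Thus $\varpi D(v,k)=\varpi L$ at every node. Letting $k\to\infty$ gives $\varpi\circ\Phi=\varpi L$, so $\varpi L$ is onto. Also $L(U_0)=U_0'$, by \eqref{eq_Dequiv} and Proposition~\ref{prop_block}(1). So $L$ is onto, and $\dim U=\dim U'$.
\end{proof}

\subsection{A bounded path}

A \emph{path} is a sequence of nodes $x_k=(v_k,k)$, $k\ge0$, which starts at $(0,0)$ and in which each node is a child of the preceding one. Its \emph{state} at time $k$ is
$$
\xi_k:=T^k(D(x_k)-L)\in\cH_0 .
$$
We have $\xi_0=0$. Since $\si(x_k)^{-1}\si(x_{k+1})$ is bounded, \eqref{eq_Dbound} gives
\begin{equation}\label{eq_state}
\|\xi_{k+1}-T\xi_k\|=\|\si(x_{k+1})^{-1}(D(x_{k+1})-D(x_k))a^{k+1}\|\le C .
\end{equation}

\begin{lemma}\label{lem_steer}
There is a path along which $\xi_k$ is bounded.
\end{lemma}

\begin{proof}
We may assume that $\cH_0\ne\{0\}$. Put $T|_{\cH_0}$ in Jordan form. Each block has coordinates $\eta^0,\dots,\eta^m$ with
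$$
\eta^0\circ T=\eta^0,\qquad \eta^i\circ T=\eta^i+\eta^{i-1}\quad(1\le i\le m).
$$
Let $\theta:\cH_0\to\R^r$ collect the coordinates $\eta^0$ of the $r$ blocks. Then $\theta(\xi_k)=\theta(D(x_k)-L)$. We first show that this vector can be made to follow any slowly moving target.

\begin{claim}
There are $\varepsilon>0$ and $K_1$ with the following property. Suppose the path has been chosen up to time $k$. Let $J$ be a multiple of $\ell$, and let $\gamma_0,\dots,\gamma_J\in\R^r$ satisfy $\gamma_0=\theta(\xi_k)$ and $|\gamma_{j+1}-\gamma_j|\le\varepsilon$. Then the path can be continued so that $|\theta(\xi_{k+j})-\gamma_j|\le K_1$ for $0\le j\le J$.
\end{claim}

\begin{proof}[Proof of claim]
After decreasing $\delta$, Lemma~\ref{lem_gain} says that in $\ell$ steps we can increase the inner product of $\theta(\xi)$ with any given unit vector by at least $\delta$. Put $\varepsilon=\delta/(2\ell)$. We proceed $\ell$ steps at a time, always pushing in the direction opposite to the current error $z=\theta(\xi)-\gamma$. By \eqref{eq_state} the error changes by a bounded amount at each step. The error $\tilde z$ after $\ell$ steps therefore satisfies
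$$
|\tilde z|^2\le|z|^2-\delta|z|+C .
$$
So $|\tilde z|\le|z|$ whenever $|z|\ge C/\delta$, and the claim follows.
\end{proof}

Let $K$ be a constant and $J$ a large multiple of $\ell$, both to be chosen. Suppose the path has been chosen up to time $k$, and that in every block
\begin{equation}\label{eq_box}
|\eta^i(\xi_k)|\le KJ^i\qquad(0\le i\le m).
\end{equation}
We will continue the path so that \eqref{eq_box} holds at time $k+J$.

Write $\partial P(j)=P(j+1)-P(j)$. For each block, let $P$ be the polynomial of degree at most $2m+1$ with
$$
\partial^{m-i}P(0)=\eta^i(\xi_k),\qquad \partial^{m-i}P(J)=0\qquad(0\le i\le m).
$$
Set $P(j)=J^m\tilde P(j/J)$. The conditions then prescribe the difference quotients of $\tilde P$, with step $1/J$ and of orders $0,\dots,m$, at the points $0$ and $1$. The prescribed values are at most $K$ in absolute value. As $J\to\infty$ these linear conditions converge to those of Hermite interpolation. So for large $J$ the coefficients of $\tilde P$ are at most $CK$, and
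$$
|\partial^{m+1}P(j)|\le CK/J\qquad(0\le j\le J).
$$

Let $\gamma_j$ collect the numbers $\partial^mP(j)$ of all the blocks. If $J$ is large in terms of $K$, the claim applies to this sequence, and we continue the path accordingly. In each block, consider the errors
$$
E^i_j:=\eta^i(\xi_{k+j})-\partial^{m-i}P(j).
$$
We have $E^i_0=0$ and $|E^0_j|\le K_1$. For $i\geq1$, \eqref{eq_state} gives $|E^i_{j+1}-E^i_j|\le|E^{i-1}_j|+C$. By induction on $i$,
$$
|E^i_j|\le K_2J^i\qquad(0\le j\le J),
$$
where $K_2$ is independent of $K$ and $J$. Note that $E^i_J=\eta^i(\xi_{k+J})$.

Now take $K=K_2$, and then fix $J$. Condition \eqref{eq_box} holds at time $0$, and is reproduced at every multiple of $J$. By \eqref{eq_state} the state is bounded at the intermediate times as well.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop_one_weight}]
Take the path given by Lemma~\ref{lem_steer}. By \eqref{eq_Dbound}, the maps
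$$
\si(x_k)^{-1}La^k=\si(x_k)^{-1}D(x_k)a^k-\xi_k,\qquad k\ge0,
$$
are bounded. The points $v_k$ converge to some $v\in U$, and $a^{-k}(v-v_k)$ is bounded. So $x_k$ is at bounded distance from $(v,a^k)$, and $\si(v,a^k)^{-1}La^k$ is bounded for $k\geq0$. For $q\in N_0$, \eqref{eq_Dequiv} gives
$$
\si(v,qa^k)^{-1}Lqa^k=\big(\si(v,qa^k)^{-1}\tau(q)\si(v,a^k)\big)\big(\si(v,a^k)^{-1}La^k\big),
$$
which is bounded by \eqref{eq_tau}. Every $n\in N$ with $\chi(n)\le0$ is at bounded distance from such an element $qa^k$. Therefore $\si(v,n)^{-1}Ln$ is bounded on $\{\chi\le0\}$. Its determinant equals $\det L$, which is nonzero by Lemma~\ref{lem_invertible}. So its inverse is bounded there too.

The translate of $f$ by $(v,a^j)$ thus satisfies the condition for $\chi$-exactness on $\{\chi\le j\}$, with linear map $\si(v,a^j)^{-1}La^j$ and with a bound independent of $j$. Any limit of these translates as $j\to\infty$ is $\chi$-exact.
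\end{proof}

\section{Nilpotent groups with a common quotient}\label{sec_nilpotent}

In this section we prove Theorem~\ref{thm_relative}. We attach many copies of suitable modules to $N$ and $N'$, apply Theorem~\ref{thm_nil}, and then cancel the modules. For a module $M$ over a Lie algebra and an automorphism $\alpha$, we write $M^\alpha$ for the module in which $x$ acts as $\alpha(x)$ does on $M$.

\subsection{A module which remembers a linear form}

\begin{lemma}\label{lem_pin}
Let $\chi,y:\fq\to\R$ be linearly independent homomorphisms from a Lie algebra $\fq$. Let $x\in\fq$ act on $M_\chi:=\R[t]/(t^{10})$ as multiplication by $\chi(x)t+y(x)(t^2+t^3)$. If $\alpha$ is an automorphism of $\fq$ with $M_\chi^\alpha\simeq M_\chi$, then $\chi\circ\alpha=\chi$ and $y\circ\alpha=y$.
\end{lemma}

\begin{proof}
For both actions, the image of $\fq$ is the plane $\Pi$ spanned by $t$ and $t^2+t^3$. This plane generates the unital algebra $\R[t]/(t^{10})$. Conjugation by an intertwining map therefore gives an automorphism $\beta$ of this algebra which preserves $\Pi$ and carries one action to the other. Write $\beta(t)=c_1t+c_2(t^2+t^3)$, where $c_1\ne0$. Then $\beta(t)^2+\beta(t)^3\in\Pi$. The coefficient of $t^9$ gives $c_2=0$. Now $c_1^2t^2+c_1^3t^3\in\Pi$ gives $c_1=1$. So $\beta$ is the identity.
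\end{proof}

\subsection{Attaching and cancelling modules}

\begin{proof}[Proof of Theorem~\ref{thm_relative}]
Multiplying on the right by bounded elements, we may arrange that $p'\circ\phi=p$. Likewise we may assume that a coarse inverse $\bar\phi$ satisfies $p\circ\bar\phi=p'$.

Replace $N$, $N'$, $Q$ by their products with $\R$, and extend $p$, $p'$, $\phi$, $\bar\phi$ by the identity. Let $y$ be the new coordinate. It suffices to find an isomorphism of the enlarged groups which has the required properties and preserves $y$, since we can then restrict it to $\ker y$. We denote the Lie algebras of the enlarged groups by $\fn,\fn',\fq$.

Let $M_1,\dots,M_s$ be a list of nilpotent $\fq$-modules which contains the given representations $u$, the modules $M_\chi$ of Lemma~\ref{lem_pin} for the given $\chi$, and a faithful module. The last exists by Ado's theorem. We may assume that at least one $\chi$ is given: we can add one unless the original $Q$ is trivial, and in that case the assertion is Theorem~\ref{thm_nil}. Choose an integer $k$ larger than the dimensions of $\fn$, $\fn'$ and all the $M_i$. Put
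$$
\fr:=\bigoplus_{i=1}^sM_i^{\oplus k^i},\qquad \fl:=\fr\rtimes\fn,\qquad \fl':=\fr\rtimes\fn'.
$$

The groups $\fr\rtimes N$ and $\fr\rtimes N'$ are simply connected and nilpotent. Since $n$ and $\phi(n)$ act in the same way on $\fr$, the map $(r,n)\mapsto(r,\phi(n))$ takes pairs at bounded distance to pairs at bounded distance. So does its coarse inverse $(r,n')\mapsto(r,\bar\phi(n'))$. The two groups are therefore quasi-isometric, and Theorem~\ref{thm_nil} gives an isomorphism $\Psi:\fl\to\fl'$.

\medskip
\emph{Step 1. $\Psi$ covers an automorphism of $\fq$.} We write $p,p'$ also for the projections of $\fl,\fl'$ to $\fq$. If $p(x)=0$, then $\ad x$ vanishes on $\fr$, and so its rank is less than $k$. If $p(x)\neq0$, then $\ad x$ is nonzero on each copy of the faithful module, and so its rank is at least $k$. The same holds in $\fl'$. Thus $\Psi(\ker p)=\ker p'$, and $p'\circ\Psi=\alpha\circ p$ for some automorphism $\alpha$ of $\fq$.

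From now on we project $\fl'$ to $\fq$ by $\alpha^{-1}\circ p'$. Then $\Psi$ commutes with the projections, and $\fl'=\fr^\alpha\rtimes\fn'$.

\medskip
\emph{Step 2. $M_i^\alpha\simeq M_i$ for every $i$.} The center of $\ker p$ is a $\fq$-module of the form $\fr\oplus\fz$, where $\fz\subset\fn$. Similarly the center of $\ker p'$ is $\fr^\alpha\oplus\fz'$, where $\fz'\subset\fn'$. These two modules are isomorphic by $\Psi$. For an indecomposable module $I$, let $[M:I]$ be its multiplicity as a direct summand of $M$. The Krull--Schmidt theorem gives
$$
[\fz:I]+\sum_{i=1}^s k^i[M_i:I]=[\fz':I]+\sum_{i=1}^s k^i[M_i^\alpha:I].
$$
All these multiplicities are less than $k$. By uniqueness of expansions in base $k$, we get $[M_i:I]=[M_i^\alpha:I]$ for all $i$ and $I$.

\medskip
\emph{Step 3. Cancellation.} By Step 2 there is a module isomorphism $\iota:\fr\to\fr^\alpha$. Let $c_0:\fl'\to\fr^\alpha$ be the projection along $\fn'$. Let $c_1:\fl'\to\fr^\alpha$ be the composition of $\Psi^{-1}$, the projection $\fl\to\fr$ along $\fn$, and $\iota$. Both maps satisfy the cocycle identity
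$$
c([x_1,x_2])=x_1\cdot c(x_2)-x_2\cdot c(x_1).
$$
The restriction of $c_0$ to $\fr^\alpha$ and the restriction of $c_1$ to $\Psi(\fr)$ are bijective. Hence for all but finitely many $t\in\R$, the cocycle $c_0+tc_1$ is bijective on both of these ideals. Its kernel $\fk$ is then a subalgebra complementary to both. Let $\psi$ be the composition
$$
\fn\simeq\fl'/\Psi(\fr)\simeq\fk\simeq\fl'/\fr^\alpha\simeq\fn'.
$$
This is an isomorphism of Lie algebras, and $p'\circ\psi=\alpha\circ p$.

By Step 2, $u\circ\alpha$ is equivalent to $u$ for each given representation $u$. By Step 2 and Lemma~\ref{lem_pin}, $\alpha$ preserves $y$ and each given $\chi$. So $\psi$ integrates to the required isomorphism.
\end{proof}

\begin{thebibliography}{CKLNO}

\bibitem[AP]{AP} J.~M. Anderson and L.~D. Pitt, \emph{Probabilistic behaviour of functions in the Zygmund spaces $\Lambda^*$ and $\lambda^*$}, Proc. London Math. Soc. \textbf{59} (1989).

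\bibitem[Cor08]{Cor08} Y.~Cornulier, \emph{Dimension of asymptotic cones of Lie groups}, J. Topol. \textbf{1} (2008).

\bibitem[Cor18]{Cor18} Y.~Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, in: New directions in locally compact groups, Cambridge Univ. Press, 2018.

\bibitem[CT]{CT} Y.~Cornulier and R.~Tessera, \emph{Geometric presentations of Lie groups and their Dehn functions}, Publ. Math. IH\'ES \textbf{125} (2017).

\bibitem[CKLNO]{CKLNO} M.~G. Cowling, V.~Kivioja, E.~Le~Donne, S.~Nicolussi~Golo and A.~Ottazzi, \emph{From homogeneous metric spaces to Lie groups}, C. R. Math. \textbf{362} (2024).

\bibitem[DD]{DD} I.~Daubechies and R.~DeVore, \emph{Approximating a bandlimited function using very coarsely quantized data: a family of stable sigma-delta modulators of arbitrary order}, Ann. of Math. \textbf{158} (2003).

\bibitem[Dye]{Dyer} J.~L. Dyer, \emph{A nilpotent Lie algebra with nilpotent automorphism group}, Bull. Amer. Math. Soc. \textbf{76} (1970).

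\bibitem[Dym]{Dym} T.~Dymarz, \emph{Large scale geometry of certain solvable groups}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem[EFW]{EFW} A.~Eskin, D.~Fisher and K.~Whyte, \emph{Coarse differentiation of quasi-isometries I, II}, Ann. of Math. \textbf{176} (2012) and \textbf{177} (2013).

\bibitem[FM]{FM} B.~Farb and L.~Mosher, \emph{On the asymptotic geometry of abelian-by-cyclic groups}, Acta Math. \textbf{184} (2000).

\bibitem[GK]{GK} T.~Gotfredsen and D.~Kyed, \emph{Cohomological induction and uniform measure equivalence}, Fund. Math. (2021).

\bibitem[Mak]{Mak} N.~G. Makarov, \emph{Probability methods in the theory of conformal mappings}, Leningrad Math. J. \textbf{1} (1990).

\bibitem[MY]{MY} F.~Manin and R.~Young, \emph{Ergodic maps do not preserve secondary cohomology operations}, arXiv:2612.49464.

\bibitem[OAI]{OAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, September 2026, \url{https://github.com/openai/math}.

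\bibitem[Pan]{Pansu} P.~Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. \textbf{129} (1989).

\bibitem[Pen]{Peng} I.~Peng, \emph{Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II}, Geom. Topol. \textbf{15} (2011).

\bibitem[Rag]{Rag} M.~S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Sau]{Sauer} R.~Sauer, \emph{Homological invariants and quasi-isometry}, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem[Sha]{Shalom} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004).

\bibitem[Xie]{Xie} X.~Xie, \emph{Large scale geometry of negatively curved $\R^n\rtimes\R$}, Geom. Topol. \textbf{18} (2014).

\end{thebibliography}

\end{document}
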